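\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\newcommand{\fin}{\hfill$\Box$\medskip}
\begin{document}
\title{Regularity of solutions to Monge-Amp\`ere equations on Calabi-Yau skeleta}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

We prove global regularity for the non-archimedean Monge-Amp\`ere equation on the essential skeleton $\Sigma$ of a polarized degeneration of Calabi-Yau manifolds. Boucksom, Favre and Jonsson \cite{BFJ2} found continuous solutions of this equation, and Yang Li \cite{L1} showed that it governs the limit of the Ricci-flat potentials.

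The torus $\R^d/\Z^d$ shows what to expect. A solution there is a multi-valued convex function
$$
u(x)=\frac12|x|^2+\varphi(x),\qquad \varphi\ \mbox{periodic},
$$
whose branches differ by affine functions. Supporting planes are replaced by the tropical theta functions
$$
\beta_p(x)=-\frac12\,{\rm dist}(x,p)^2 .
$$
If $\det D^2u$ lies between two positive constants, then $\beta_p-\varphi$ has a single maximum point, and this point depends homeomorphically on $p$; see Caffarelli and Viaclovsky \cite{CV}. In mirror symmetry this map is the Legendre transform from one base to the other.

A general skeleton is not covered by $\R^d$, since its affine structure branches. Blum and Liu \cite{BL} recently showed that it nevertheless carries tropical theta functions. For maximal degenerations Li \cite{L2} deduced that the solution $\varphi$ satisfies a real Monge-Amp\`ere equation on an open set of full measure. Singularities of Pogorelov type were not excluded there; they are removed as a null set by the theorem of Mooney \cite{M}. Li also interpreted $\varphi$ as the potential of an optimal transport from $\Sigma$ to a measure space $(B,\nu)$ of limits of theta functions, and he proposed that $(B,\nu)$ is the skeleton of the mirror family. Since mirror families should have the same base, this raises the problem of whether the transport is a homeomorphism. For maximal degenerations we know of an answer only for tori, and for symmetric data on the boundary of a simplex \cite{HJMM,AHJMM}.

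We show that the answer is affirmative for every polarized degeneration, maximal or not, and every density between two positive constants (Theorem \ref{main}). The transport map is bi-H\"older on all of $\Sigma$, with an exponent depending only on the dimension and the ratio of the two constants. It follows that $\varphi$ is strictly convex on every closed face, that Pogorelov singularities do not occur, and that $B$ is homeomorphic to $\Sigma$. For Batyrev's mirror pairs we also prove Li's proposed identification (Theorem \ref{toric}).

The method has a parallel in the work of Caffarelli and YanYan Li \cite{CL} on multi-valued solutions. In the proof of their Theorem 1.2, a solution is controlled at the branch set by a single fact: almost every segment lifts to the covering space, and all subsolutions are convex along the lift. We construct such segments in $\Sigma$ and in $B$, issuing from any point. Convexity along them is then the only information about the branch set that we need.

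\section{Theta functions and the equation on the skeleton}

Let $X_t$, $0<|t|<1$, be a family of connected projective manifolds of dimension $n$, meromorphic at $t=0$, with nowhere vanishing holomorphic $n$-forms $\Omega_t$ and a relatively ample line bundle $L$. After a base change we assume that the family has a semistable model, and we extend $L$ to it. We may replace $L$ by a power, so we take it very ample on $X_t$. Let
$$
\K=\C((t)),\qquad R_k=H^0(X_\K,kL),\qquad N_k=\dim R_k .
$$
For $\sigma\in R_k$ and a point $z$ of the Berkovich space $X^{an}$, $|\sigma|_z$ denotes the absolute value of $\sigma$ in a local frame of the model, normalized by $|t|_z=e^{-1}$.

Multiplying $\Omega_t$ by a power of $t$, we arrange that its log discrepancy $\rho$ has minimum $0$ on $X^{an}$. The essential skeleton is $\Sigma=\{\rho=0\}$. It is a connected finite complex of standard simplices, of pure dimension $d\le n$; see \cite{NX,BJ}. We assume $d\ge1$. Let $|z-z'|$ be the path distance on $\Sigma$, and let $|A|=\int_A dz$ be the Lebesgue measure of total mass one. Let $\Sigma_k$ be the set of points with barycentric coordinates in $\frac1k\Z$. These are the points $z\in\Sigma$ at which $\log|F|_z\in\frac1k\Z$ for every rational function $F\neq0$. The sets $\Sigma_k$ are asymptotically equidistributed, and $\#\Sigma_k\sim ck^d$.

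Nonzero vectors $v_1,\dots,v_N$ of a normed $\K$-vector space are orthogonal if $\|\sum a_iv_i\|=\max|a_i|\,\|v_i\|$ for all $a_i\in\K$. Equivalently, $\|v_1\wedge\dots\wedge v_N\|=\prod\|v_i\|$; see \cite{BE}. We use the following known results.

\medskip

\noindent(A) (\cite{BFJ1}, \cite[Lemma 2.3]{L1}.) For $0\ne\sigma\in R_k$, the function $\frac1k\log|\sigma|_z$ is convex on each face of $\Sigma$, and Lipschitz with a constant independent of $k$ and $\sigma$. Every rational piecewise affine function on $\Sigma$ is a multiple of a difference of two functions of the form $\max_j\log|\sigma_j|_z$, where the $\sigma_j$ are finitely many sections, all of one degree.

\medskip

\noindent(B) (\cite[Theorem 1.3]{BL}.) After replacing $L$ by a power, each $R_k$ has a basis $\{\theta_\alpha\}$ which is orthogonal for $|\cdot|_z$ at every $z\in\Sigma$.

\medskip

\noindent(C) (\cite{BFJ2,BGJKM}.) For a probability measure $\mu$ on $\Sigma$ there is a continuous semipositive potential $\varphi$ on $X^{an}$, unique up to a constant, with
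\begin{equation}
{\rm MA}(\varphi)=(L^n)\,\mu .
\label{MA}
\end{equation}
By the domination principle, the supremum of $|\sigma|e^{-k\varphi}$ over $X^{an}$ is attained on $\Sigma$ for every $\sigma\in R_k$.

\medskip

\noindent(D) (\cite{BE,BFJ2,BGJKM}.) Write $\|\sigma\|_\psi=\sup_{X^{an}}|\sigma|e^{-k\psi}$ on $R_k$, and $\det\|\cdot\|_\psi$ for the induced norm on $\Lambda^{N_k}R_k$. If $\varphi$ solves (\ref{MA}) and $g\in C^0(X^{an})$, then
$$
\lim_{k\to\infty}\frac1{kN_k}\log\frac{\det\|\cdot\|_{\varphi+\tau g}}{\det\|\cdot\|_\varphi}
=-\tau\int g\,d\mu+o(\tau)\qquad\mbox{as}\ \tau\to0 .
$$

We fix bases as in (B) and call their elements theta sections. Property (B) survives small $t$-adic perturbations, so we take them convergent for small $t\ne0$. Give $C^0(\Sigma)/\R$ the norm $\|\beta\|=\osc_\Sigma\beta$. Let $\Theta_k$ consist of the functions $\frac1k\log|\theta_\alpha|_z$, $\theta_\alpha\in R_k$, and set
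$$
B=\overline{\textstyle\bigcup_k\Theta_k}\ \subset\ C^0(\Sigma)/\R .
$$
By (A), $B$ is compact. By (B), each $\frac1k\log|\sigma|_z$ is a maximum of elements of $\Theta_k$ plus constants. Finitely many rational piecewise affine functions give a bi-Lipschitz embedding of $\Sigma$, so (A) yields
\begin{equation}
c\,|z-z'|\le\osc_{\beta\in B}\big(\beta(z)-\beta(z')\big)\le C|z-z'| .
\label{sep}
\end{equation}

Let $\nu_k$ be the uniform probability measure on $\Theta_k$, counted with multiplicity. Let $\nu$ be a weak limit, along some sequence $R\to\infty$, of
\begin{equation}
\frac1{\log R}\int_1^R\nu_{\lceil r\rceil}\,\frac{dr}r .
\label{avg}
\end{equation}
We will see in Corollary \ref{cor2} that in fact $\nu_k\to\nu$. For a solution $\varphi$ of (\ref{MA}), define
$$
D(z,\beta)=\max_\Sigma(\beta-\varphi)-(\beta-\varphi)(z),\qquad (z,\beta)\in\Sigma\times B .
$$
This function is continuous and nonnegative. The next statement is a form of Li's transport interpretation \cite{L1,L2}; we prove it in our setting.

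\begin{thm}
For $\nu$-almost every $\beta$ there is exactly one $z$ with $D(z,\beta)=0$, and the map $\beta\mapsto z$ pushes $\nu$ to $\mu$. The same is true for any weak limit point of $\{\nu_k\}$ in place of $\nu$.
\label{plan}
\end{thm}

\noindent{\bf Proof.}\ Extend $g\in C^0(\Sigma)$ continuously to $X^{an}$. The norm $\|\cdot\|_{\varphi+\tau g}$ is at least the corresponding supremum over $\Sigma$, with equality at $\tau=0$ by (C). The theta sections are orthogonal for every such supremum over $\Sigma$. Hence (D) gives
$$
\int_B\Big(\max_\Sigma(\beta-\varphi-\tau g)-\max_\Sigma(\beta-\varphi)\Big)d\nu\le-\tau\int g\,d\mu+o(\tau).
$$
Let $M_\beta=\{D(\cdot,\beta)=0\}$. For $\tau>0$ the integrand is at least $-\tau\min_{M_\beta}g$. Using both $g$ and $-g$, we obtain
$$
\int_B\max_{M_\beta}g\,d\nu\le\int_\Sigma g\,d\mu\le\int_B\min_{M_\beta}g\,d\nu .
$$
Both inequalities are therefore equalities. Letting $g$ run through a countable dense set proves the theorem. \fin

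\section{Segments in the space of theta functions}

Let $z\in\Sigma$, $\beta_0,\beta_1\in B$ and $0<s<1$. We call $\gamma\in B$ an {\it $s$-point between $\beta_0$ and $\beta_1$, seen from $z$}, if
\begin{equation}
\gamma-\gamma(z)\le(1-s)\big(\beta_0-\beta_0(z)\big)+s\big(\beta_1-\beta_1(z)\big)\qquad\mbox{on}\ \Sigma .
\label{segB}
\end{equation}
Given $z$, $\beta_0$ and a compact set $A\subset B$, let $A_s$ be the set of all $s$-points between $\beta_0$ and points of $A$. We call it the contraction of $A$ towards $\beta_0$.

Condition (\ref{segB}) is closed in all its variables. Thus $A_s$ is compact, and any neighborhood of $A_s$ still contains the contraction after $z,\beta_0,s$ are slightly changed and $A$ is slightly enlarged. In particular $\nu(A_s)$ is upper semicontinuous in these data.

Inequality (\ref{segB}) is the synthetic form of nonnegative cross-curvature \cite{LTV}, and the estimate below has the form of the measure contraction property \cite{O}. It expresses the convexity of Okounkov bodies and of the Chebyshev transform \cite{WN}, which Li also uses in \cite{L2}.

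\begin{thm}
For all $z\in\Sigma$, $\beta_0\in B$, $0<s<1$ and every nonempty compact $A\subset B$, the set $A_s$ is nonempty and
$$
\nu(A_s)\ge s^n\nu(A).
$$
\label{thmB}
\end{thm}

\noindent{\bf Proof of Theorem \ref{thmB}.}\ Expand a section $\sigma\neq0$ in theta sections. By (B), each term is bounded by $|\sigma|$ on all of $\Sigma$, and some term has the same absolute value as $\sigma$ at $z$. Apply this to a product of powers of two theta sections. It gives $s$-points between any two elements of $\bigcup_k\Theta_k$, for every rational $s$. By compactness, $s$-points always exist.

For the estimate we may assume, by semicontinuity, that $\beta_0$ comes from a theta section $\theta\in R_l$. Fix $0\ne\sigma_1\in R_1$. For large $r$ let
$$
k=\lceil sr\rceil,\quad k'=\lceil r\rceil,\quad k'-k=jl+i\ \ (0\le i<l),\quad \sigma=\theta^j\sigma_1^i .
$$
Let $\{\theta_\alpha\}$ and $\{\theta'_\delta\}$ be the bases of $R_k$ and $R_{k'}$, and write
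$$
\sigma\theta_\alpha=\sum_\delta m_{\alpha\delta}\theta'_\delta .
$$
The sections $\sigma\theta_\alpha$ are orthogonal for $|\cdot|_z$, so their wedge product has norm $\prod|\sigma\theta_\alpha|_z$. Some term of some maximal minor of $(m_{\alpha\delta})$ must attain this norm. That term defines an injection $\alpha\mapsto\delta(\alpha)$ such that
$$
|m_{\alpha\delta(\alpha)}\theta'_{\delta(\alpha)}|\le|\sigma\theta_\alpha|\ \ \mbox{on}\ \Sigma,\qquad\mbox{with equality at}\ z .
$$
Hence the functions $\gamma$ and $\beta_1$ given by $\theta'_{\delta(\alpha)}$ and $\theta_\alpha$ satisfy (\ref{segB}) up to an error $O(1/r)$, uniformly in $\alpha$.

Let $U$ be an open neighborhood of $A_s$. By compactness there is an open $V\supset A$ such that, for large $r$, $\beta_1\in V$ implies $\gamma\in U$. Then
$$
N_{k'}\,\nu_{k'}(U)\ge N_k\,\nu_k(V).
$$
We have $N_k/N_{k'}\to s^n$, and the limit of (\ref{avg}) is unchanged when $\lceil r\rceil$ is replaced by $\lceil sr\rceil$. Therefore $\nu(\overline U)\ge s^n\nu(V)\ge s^n\nu(A)$. Shrinking $U$ completes the proof. \fin

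\begin{cor}
{\rm(i)} If $z\ne z'$, every level set of $\beta\mapsto\beta(z')-\beta(z)$ is $\nu$-null.

{\rm(ii)} For $z\in\Sigma$ and $\beta\in B$ there is $\gamma\in\supp\nu$ with $\gamma-\gamma(z)\le\beta-\beta(z)$.
\label{corB}
\end{cor}

\noindent{\bf Proof.}\ (i) By (\ref{sep}), $g(\beta)=\beta(z')-\beta(z)$ is not constant. Let $a>\min g$. The contraction of $\{g\le a\}$ towards a minimum point of $g$, seen from $z$, lies in $\{g<a\}$. Sending $s\to1$ gives $\nu\{g=a\}=0$. For $a=\min g$, exchange $z$ and $z'$.

(ii) The contraction of $B$ towards $\beta$ has positive measure, so it meets $\supp\nu$. Send $s\to0$. \fin

\section{Segments in the skeleton}

We now exchange the roles of the two spaces. Let $\beta\in B$, $z_0,z_1\in\Sigma$ and $0<s<1$. We call $y\in\Sigma$ an {\it $s$-point between $z_0$ and $z_1$, seen from $\beta$}, if
\begin{equation}
(\gamma-\beta)(y)\le(1-s)(\gamma-\beta)(z_0)+s(\gamma-\beta)(z_1)\qquad\forall\ \gamma\in B .
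\label{segS}
\end{equation}
The points $z_0$ and $z_1$ need not lie in a common face. The contraction $A_s$ of a compact set $A\subset\Sigma$ towards $z_0$ is defined as before, and $|A_s|$ is again upper semicontinuous in the data.

These segments are analogous to the lifted segments of \cite{CL}. They resemble the broken lines of \cite{GHKK}, but their construction uses no curve counts.

\begin{thm}
We have $\supp\nu=B$. For all $\beta\in B$, $z_0\in\Sigma$, $0<s<1$ and every nonempty compact $A\subset\Sigma$, the set $A_s$ is nonempty and
$$
|A_s|\ge s^d|A| .
$$
\label{thmS}
\end{thm}

\noindent{\bf Proof of Theorem \ref{thmS}.}\ {\it Step 1. Let $z_0\in\Sigma_{k_0}$, $z_1\in\Sigma_{k_1}$, $k=k_0+k_1$ and $s=k_1/k$. Then, seen from any $\beta$, there is an $s$-point in $\Sigma_k$.}

Since $\Sigma_k$ is finite, we may assume that $\beta$ comes from a theta section $\theta$. Consider the envelope
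\begin{equation}
\Phi(y)=\max_{\gamma\in B}\big(\gamma(y)-(1-s)\gamma(z_0)-s\gamma(z_1)\big).
\label{Phi}
\end{equation}
A point $y$ satisfies (\ref{segS}) exactly when $\beta$ attains this maximum. Define a norm on each $R_l$ by
\begin{equation}
N\Big(\sum a_\alpha\theta_\alpha\Big)=\max_\alpha|a_\alpha|\,|\theta_\alpha|_{z_0}^{1-s}|\theta_\alpha|_{z_1}^{s}.
\label{N}
\end{equation}
By the choice of $s$, $\log N$ takes values in $\frac1k\Z$ on nonzero sections. For $0\neq\sigma\in R_l$ let $u_\sigma(y)=\log|\sigma|_y-l\Phi(y)$. These functions are continuous, and $u_{\sigma\sigma'}=u_\sigma+u_{\sigma'}$. By Lemma \ref{A.1} of the Appendix,
\begin{equation}
\max_\Sigma u_\sigma=\log N(\sigma)\in\tfrac1k\Z .
\label{touch}
\end{equation}

List the theta sections of all degrees as $\sigma_1=\theta,\sigma_2,\dots$. Put $Y_0=\Sigma$, and let $Y_i$ be the set of maximum points of $u_{\sigma_i}$ on $Y_{i-1}$. For every $\sigma$,
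$$
\max_{Y_i}u_\sigma=\lim_{m\to\infty}\Big(\max_{Y_{i-1}}u_{\sigma\sigma_i^m}-m\max_{Y_{i-1}}u_{\sigma_i}\Big),
$$
so $\max_{Y_i}u_\sigma\in\frac1k\Z$ by induction. Choose $y\in\bigcap Y_i$. Then $u_{\sigma_i}(y)\in\frac1k\Z$ for all $i$. By (B), $\log|\sigma/\sigma'|_y\in\frac1k\Z$ for any two nonzero sections of equal degree, so $y\in\Sigma_k$. Since $y\in Y_1$, (\ref{touch}) for $\sigma=\theta$ says that $\beta$ attains the maximum in (\ref{Phi}) at $y$. This proves Step 1. By compactness, $s$-points exist for all $z_0,z_1,s,\beta$.

\medskip

{\it Step 2. The support of $\nu$.} Let $\beta\in B$ and $z_0,\dots,z_r\in\Sigma$. Taking successive $\frac12$-points, we find $y\in\Sigma$ and weights $s_i>0$, $\sum s_i=1$, such that
$$
(\gamma-\beta)(y)\le\sum s_i(\gamma-\beta)(z_i)\qquad\forall\ \gamma\in B .
$$
Corollary \ref{corB}(ii) gives $\gamma\in\supp\nu$ which, after adding a constant, satisfies $\gamma\le\beta$ and $\gamma(y)=\beta(y)$. It follows that $\gamma(z_i)=\beta(z_i)$ for every $i$. Let the $z_i$ form finer and finer nets. The uniform Lipschitz bound then gives $\beta\in\supp\nu$.

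\medskip

{\it Step 3. Counting.} In Step 1, suppose that the same $y\in\Sigma_k$ is an $s$-point for two different endpoints $z_1,z_1'\in\Sigma_{k_1}$. If $\Phi,\Phi'$ are the two envelopes (\ref{Phi}), then
$$
s\big(\beta(z_1')-\beta(z_1)\big)=\Phi(y)-\Phi'(y).
$$
The right side does not depend on $\beta$. By Corollary \ref{corB}(i), $\beta$ lies in a $\nu$-null set. There are countably many choices of $k_0,k_1,z_0,z_1,z_1',y$. By Step 2, the $\beta$ which avoid all these null sets are dense in $B$.

Take such a $\beta$, a rational point $z_0$, a rational $s$, and an open set $V\supset A$. For sufficiently divisible $k$, Step 1 gives an injection
$$
\Sigma_{sk}\cap V\longrightarrow\Sigma_k\cap(\overline V)_s .
$$
Dividing by $\#\Sigma_k$ and sending $k\to\infty$, we get $|(\overline V)_s|\ge s^d|V|\geq s^d|A|$. By semicontinuity we may shrink $V$ to $A$, and then pass to arbitrary $\beta$, $z_0$ and $s$. This proves Theorem \ref{thmS}. \fin

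\begin{cor}
If $\beta\ne\beta'$ in $B$, every level set of $\beta'-\beta$ in $\Sigma$ has measure zero.
\label{corS}
\end{cor}

\noindent{\bf Proof.}\ Let $g=\beta'-\beta$ and $a>\min g$. The contraction of $\{g\le a\}$ towards a minimum point of $g$, seen from $\beta$, lies in $\{g<a\}$. Send $s\to1$. For $a=\min g$, exchange $\beta$ and $\beta'$. \fin

\section{Solutions with bounded right hand side}

In this section $\varphi$ solves (\ref{MA}), and for some positive constants $\lambda\le\Lambda$,
\begin{equation}
\lambda\,dz\le\mu\le\Lambda\,dz .
\label{dens}
\end{equation}
This includes the limit of the Calabi-Yau volume forms \cite{BJ}.

\begin{thm}
Assume (\ref{dens}). For every $z\in\Sigma$ there is exactly one $Tz\in B$ such that $Tz-\varphi$ attains its maximum at $z$. The map $T:\Sigma\to B$ is a homeomorphism, and $T_*\mu=\nu$. Moreover, with $K=C(n)\Lambda/\lambda$,
\begin{equation}
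D(z',\gamma)\le K\max\{D(z',\beta),D(z,\beta),D(z,\gamma)\}
\label{eng}
\end{equation}
for all $z,z'\in\Sigma$ and $\beta,\gamma\in B$, and
\begin{equation}
c\,|z-z'|^{K+1}\le D(z,Tz')\le\|Tz-Tz'\|\le C|z-z'|^{\frac1{K+1}} .
\label{hol}
\end{equation}
Here $c,C>0$ depend only on the polarized model and on $\Lambda/\lambda$.
\label{main}
\end{thm}

Inequality (\ref{eng}) is the engulfing property of sections. Its use for H\"older estimates in $\R^n$ goes back to \cite{C2,GH,FM}; see also \cite{JS} for convex domains and \cite{FKM} for smooth costs. Those arguments normalize sections in affine coordinates, which we do not have. We compare the two contractions instead.

\medskip

\noindent{\bf Proof of Theorem \ref{main}.}\ Call $z$ and $\beta$ partners if $D(z,\beta)=0$. For a compact subset $A$ of either space, let $A^*$ be the compact set of partners of its points. Theorem \ref{plan} gives
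\begin{equation}
\nu(A^*)\ge\lambda|A|\quad(A\subset\Sigma),\qquad\Lambda|A^*|\ge\nu(A)\quad(A\subset B).
\label{star}
\end{equation}
Every $\beta$ has a partner. So does every $z$, since $B^*$ is closed and has full $\mu$-measure. Define the sections
$$
S(\beta,h)=\{z\ |\ D(z,\beta)\le h\},\qquad S^*(z,h)=\{\beta\ |\ D(z,\beta)\le h\}.
$$

In terms of $D$, (\ref{segS}) says that for all $\gamma\in B$,
\begin{equation}
\begin{split}
D(y,\beta)-D(y,\gamma)\le{}&(1-s)\big(D(z_0,\beta)-D(z_0,\gamma)\big)\\
&+s\big(D(z_1,\beta)-D(z_1,\gamma)\big),
\end{split}
\label{DS}
\end{equation}
and (\ref{segB}) says that for all $y\in\Sigma$,
\begin{equation}
\begin{split}
D(z,\gamma)-D(y,\gamma)\le{}&(1-s)\big(D(z,\beta_0)-D(y,\beta_0)\big)\\
&+s\big(D(z,\beta_1)-D(y,\beta_1)\big).
\end{split}
\label{DB}
\end{equation}
Taking $y$ and $\gamma$ to be partners, we obtain two rules.

\medskip

\noindent(a) Let $A_s$ be the contraction of $A=S(\beta,h)$ towards $z_0\in A$, seen from $\beta$. Then $A_s\subset A$ and $(A_s)^*\subset S^*(z_0,h/(1-s))$.

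\medskip

\noindent(b) Let $A_s$ be the contraction of $A=S^*(z,h)$ towards $\beta_0\in A$, seen from $z$. Then $A_s\subset A$ and $(A_s)^*\subset S(\beta_0,h/(1-s))$.

\medskip

\noindent If $z_0$ is a partner of $\beta$ in (a), then even $A_s\subset S(\beta,sh)$. Since $d\le n$, Theorem \ref{thmS} gives
\begin{equation}
|S(\beta,sh)|\ge s^n|S(\beta,h)| .
\label{dbl}
\end{equation}

{\it Step 1. Engulfing.} Let $h>0$ bound the three numbers on the right of (\ref{eng}). Choose $s$ with $s^n=3/4$, and put $H=h/(1-s)$. The contractions of $S(\beta,h)$ towards $z$ and towards $z'$ each fill at least three quarters of it, so their intersection fills at least half. Let $E$ be the set of partners of this intersection. By (a) and (\ref{star}),
$$
E\subset S^*(z,H)\cap S^*(z',H),\qquad\nu(E)\ge\frac\lambda2|S(\beta,h)|>0 .
$$
Next contract $S^*(z,H)$ by the factor $\frac12$ towards $\beta$. By Theorem \ref{thmB}, (b), (\ref{star}) and (\ref{dbl}),
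$$
2^{-n}\nu(S^*(z,H))\le\Lambda|S(\beta,2H)|\le\Lambda(2H/h)^n|S(\beta,h)| .
$$
Hence $\nu(E)\ge2\kappa\,\nu(S^*(z,H))$, where $\kappa=c(n)\lambda/\Lambda$.

Finally contract $S^*(z,H)$ towards $\gamma$ by the factor $s'=(1-\kappa)^{1/n}$. The contraction lies in $S^*(z,H)$ and omits at most the fraction $\kappa$ of it. It therefore contains some $\gamma'\in E$. Apply (\ref{DB}) to $\gamma'$ with $y=z'$:
$$
-H\le D(z,\gamma')-D(z',\gamma')\le(1-s')\big(H-D(z',\gamma)\big)+s'H .
$$
Thus $D(z',\gamma)\le2H/(1-s')\le2nH/\kappa$, which proves (\ref{eng}).

\medskip

{\it Step 2. If $z_0$ and $\beta_0$ are partners, then for all $z$ and $\beta$,}
\begin{equation}
(\beta-\beta_0)(z)-(\beta-\beta_0)(z_0)\le C\min\{D(z,\beta_0),D(z_0,\beta)\}^{\frac1{K+1}} .
\label{cross}
\end{equation}
Fix $\beta$. The left side equals
$$
u(z)=D(z,\beta_0)+D(z_0,\beta)-D(z,\beta).
$$
For $0\le\epsilon\le1$ let
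$$
g(\epsilon)=\max_{z\in\Sigma}\big(\epsilon u(z)-D(z,\beta_0)\big).
$$
This function is convex, and $0\le g\le C$. Let $g$ be differentiable at $\epsilon\in(0,1)$, and let $y$ be a maximum point. Then $u(y)=g'(\epsilon)$, so $D(y,\beta_0)=\epsilon g'(\epsilon)-g(\epsilon)$. Let $\gamma$ be an $\epsilon$-point between $\beta_0$ and $\beta$, seen from $y$. By (\ref{DB}),
$$
D(y,\gamma)-D(z,\gamma)\le\epsilon u(z)-D(z,\beta_0)-g(\epsilon)\le0\qquad\forall\ z\in\Sigma .
$$
Taking for $z$ a partner of $\gamma$ gives $D(y,\gamma)=0$. Taking $z=z_0$ then gives $D(z_0,\gamma)\ge g(\epsilon)$. By (\ref{eng}),
$$
g(\epsilon)\le D(z_0,\gamma)\le KD(y,\beta_0)=K\big(\epsilon g'(\epsilon)-g(\epsilon)\big).
$$
So $\epsilon^{-1-1/K}g(\epsilon)$ is nondecreasing, and $g(\epsilon)\le C\epsilon^{1+1/K}$. Consequently
$$
u(z)\le\epsilon^{-1}D(z,\beta_0)+C\epsilon^{1/K}\qquad\forall\ 0<\epsilon\le1 .
$$
Optimizing in $\epsilon$, and using $u\le C$ when $D(z,\beta_0)>1$, we get $u(z)\le CD(z,\beta_0)^{1/(K+1)}$.

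This argument used only partners, $s$-points and (\ref{eng}). All of these, and the formula for $u$, are symmetric in $\Sigma$ and $B$. The same argument with (\ref{DS}) in place of (\ref{DB}) gives the other half of (\ref{cross}).

\medskip

{\it Step 3. Conclusion.} Let $(z_0,\beta_0)$ and $(z_1,\beta_1)$ be pairs of partners, and let $h=D(z_1,\beta_0)$. By (\ref{eng}), $D(z_0,\beta_1)\le Kh$. Also
\begin{equation}
0\le h\le h+D(z_0,\beta_1)=(\beta_1-\beta_0)(z_1)-(\beta_1-\beta_0)(z_0).
\label{mono}
\end{equation}
Let $f(\beta)=\beta(z_1)-\beta(z_0)$. Applying (\ref{cross}) at each pair bounds both $\max f-f(\beta_0)$ and $f(\beta_1)-\min f$ by $Ch^{1/(K+1)}$. Since $f(\beta_0)\le f(\beta_1)$ by (\ref{mono}), this bounds $\osc f$. The function $\beta_1-\beta_0$ on $\Sigma$ is treated in the same way. With (\ref{sep}) and (\ref{mono}) we arrive at
$$
|z_1-z_0|+\|\beta_1-\beta_0\|\le Ch^{\frac1{K+1}},\qquad
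h\le\min\{\|\beta_1-\beta_0\|,\ C|z_1-z_0|\}.
$$
So each point of either space has exactly one partner, and (\ref{hol}) holds. Theorem \ref{plan} gives $T_*\mu=\nu$. This proves Theorem \ref{main}. \fin

\begin{cor}
If $z,z'$ lie in a closed face of $\Sigma$, then
$$
\varphi(z)+\varphi(z')-2\varphi\Big(\frac{z+z'}2\Big)\ge c\,|z-z'|^{K+1}.
$$
Suppose further that $d=n$. Let $U$ be any open subset of the open $n$-faces over which $\varphi$ factors through the retraction of $X^{an}$ to the dual complex of the model. Then $\varphi\in C^{1,\alpha}_{loc}(U)$ for some $\alpha>0$, and $\varphi\in C^\infty(U)$ if the density of $\mu$ is smooth in $U$.
\label{cor1}
\end{cor}

\noindent{\bf Proof.}\ Let $y$ be the midpoint. Since $Ty$ is convex on the face, the left side is at least $D(z,Ty)+D(z',Ty)$, and (\ref{hol}) applies. By Vilsmeier's theorem \cite{V}, $\varphi$ is an Alexandrov solution of $\det D^2\varphi={\rm const}\cdot d\mu/dz$ in $U$. It is strictly convex, so Caffarelli's interior estimates \cite{C1,C2} apply at every point of $U$. \fin

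By \cite{L2}, $U$ can be taken of full measure. The singular set which is deleted from it in \cite{L2} is thus empty. In contrast, the triple point solutions of \cite{CL} are built from Pogorelov's example and are linear along the three edges which meet at the vertex.

\begin{cor}
The space $B$ is homeomorphic to $\Sigma$, the measures $\nu_k$ converge weakly to $\nu$, and $\Theta_k\subset\Theta_{jk}$ for all $j,k\geq 1$.
\label{cor2}
\end{cor}

\noindent{\bf Proof.}\ Apply Theorem \ref{main} with $\mu=dz$. By Theorem \ref{plan}, every limit point of $\{\nu_k\}$ equals $T_*\mu$. Let $\beta\in\Theta_k$ come from $\theta$. Expanding $\theta^j$ writes $\beta$ as a maximum of elements of $\Theta_{jk}$ plus constants. A term which attains this maximum at $T^{-1}\beta$ is a partner of that point, and so equals $\beta$. \fin

\section{Toric hypersurfaces and the mirror skeleton}

We now identify $B$ for the mirror pairs of Batyrev \cite{Ba}. Let $\Delta\subset\R^{n+1}$ be a reflexive lattice polytope, with polar
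$$
\Delta^\vee=\{x\ |\ m\cdot x\le1\ \ \forall\ m\in\Delta\}.
$$
Let ${\cal A}\subset\partial\Delta$ and ${\cal A}^\vee\subset\partial\Delta^\vee$ be sets of lattice points containing the vertices. For positive integers $a_m$ and $b_v$ put
$$
P=\{x\ |\ m\cdot x\le a_m\ \ \forall\ m\in{\cal A}\},\qquad
Q=\{p\ |\ p\cdot v\le b_v\ \ \forall\ v\in{\cal A}^\vee\}.
$$
We assume that $Q$ is a lattice polytope, that each $v$ defines a facet $Q_v$, and that the normals $v$ at any one vertex of $Q$ lie in a common facet of $\Delta^\vee$. Then $Q$ defines a crepant partial resolution $Y$ of the toric variety of $\Delta$, with an ample line bundle $L$. We assume the same of $P$ and its facets $P_m$. Let $X\subset Y$ be the family
$$
W:=1+\sum_{m\in{\cal A}}c_mt^{a_m}w^m=0,
$$
with general $c_m\in\C^*$. The mirror family $X^\vee$ is obtained by exchanging $(\Delta,a)$ and $(\Delta^\vee,b)$. We assume that both families are smooth; for $n\le3$ this holds for maximal triangulations \cite{Ba}. The base change and the power of $L$ in Section 1 only multiply $a$ and $b$ by integers.

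On the tropical hypersurface, the log discrepancy of the residue of $W^{-1}\bigwedge d\log w_i$ is $\max\{0,\max_m(m\cdot x-a_m)\}$. This gives the standard identification of $\Sigma$ with $\partial P$, under which $\log|w^p|_x=p\cdot x$ and $dz$ is the normalized lattice measure. Likewise the skeleton of $X^\vee$ is $\partial Q$.

The monomials $w^p$ need not be theta sections. Indeed, transport with the cost $p\cdot x$ can fail to solve the Monge-Amp\`ere equation, as Andreasson and Hultgren \cite{AH} showed.

\begin{thm}
There is a homeomorphism $\pi:B\to\partial Q$ which maps $\Theta_k$ onto $\partial Q\cap\frac1k\Z^{n+1}$ and pushes $\nu$ to the normalized lattice measure. Hence, for $\mu=dz$, the map $\pi\circ T$ is a measure preserving homeomorphism from the skeleton of $X$ to the skeleton of $X^\vee$.
\label{toric}
\end{thm}

\noindent{\bf Proof of Theorem \ref{toric}.}\ We measure sections in the frame $w^0$. This adds one fixed function to $\varphi$ and to all elements of $B$, and so changes nothing above.

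Call an interior point $\xi$ of $P$ generic if $1,\xi_1,\dots,\xi_{n+1}$ are rationally independent. For $v\in{\cal A}^\vee$, let $x_v=\xi+\tau_vv\in\partial P$ with $\tau_v>0$. Consider a nonzero sum $\sigma=\sum f_pw^p$, $f_p\in\K$, over the lattice points of $\partial(kQ)$. For generic $\xi$, a single $p$ attains
$$
N_\xi(\sigma):=\max_p|f_p|e^{p\cdot\xi}.
$$
For any $p'\in kQ$ we have $e^{-k\tau_vb_v}|w^{p'}|_{x_v}\le e^{p'\cdot\xi}$, with equality exactly when $p'\in kQ_v$. So if the maximizing $p$ lies in $kQ_v$, its term strictly dominates the others at $x_v$. Therefore
\begin{equation}
N_\xi(\sigma)=\max_ve^{-k\tau_vb_v}|\sigma|_{x_v},\qquad
|\sigma|_{x_v}=|f_p|e^{p\cdot x_v}\ \ \mbox{if}\ p\in kQ_v .
\label{Nxi}
\end{equation}
In particular the boundary monomials are independent in $R_k$. They form a basis, because $R_k=H^0(Y_\K,kL)/W H^0(Y_\K,kL+K_Y)$ by toric vanishing, and $H^0(Y_\K,kL+K_Y)$ is spanned by the interior monomials.

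By (B) and (\ref{Nxi}), the theta sections $\theta_\alpha=\sum f_{\alpha p}w^p$ are orthogonal for $N_\xi$. Choose a bijection $\alpha\mapsto p_\alpha$ with $\prod|f_{\alpha p_\alpha}|\ge|\det(f_{\alpha p})|$. Then
$$
\prod_\alpha N_\xi(\theta_\alpha)=|\det(f_{\alpha p})|\prod_pe^{p\cdot\xi}\le\prod_\alpha|f_{\alpha p_\alpha}|e^{p_\alpha\cdot\xi}.
$$
Hence $p_\alpha$ is the maximizing exponent of $\theta_\alpha$ for every generic $\xi$. Let $\beta\in\Theta_k$ come from $\theta_\alpha$, and put $q=p_\alpha/k$. The first identity in (\ref{Nxi}) gives
$$
\max_v\big(\beta(x_v)-\tau_vb_v\big)=q\cdot\xi+{\rm const}
$$
for all generic $\xi$. Evaluating at $n+2$ affinely independent points $\xi$, we see that $q$ is a Lipschitz function of $\beta$. It extends to a continuous map $\pi:B\to\partial Q$. This map sends $\nu_k$ to the uniform measure on $\partial Q\cap\frac1k\Z^{n+1}$, so it is onto and sends $\nu$ to the lattice measure.

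It remains to prove that $\pi$ is injective. If $m\in{\cal A}$ and $m\cdot v=1$, a dense set of points of $P_m$ have the form $x_v$ with $\xi$ generic. So the second identity in (\ref{Nxi}) gives, for $\beta\in\Theta_k$ with $\pi(\beta)\in Q_v$,
\begin{equation}
\beta(x)=\pi(\beta)\cdot x+{\rm const}\qquad\mbox{on}\ P_m .
\label{lin}
\end{equation}
Given $q\in\partial Q$, our hypothesis provides a vertex $m$ of $\Delta$ with $m\cdot v=1$ for all facets $Q_v$ containing $q$. These facets cover a neighborhood of $q$ in $\partial Q$, so (\ref{lin}) passes to the limit for every $\beta\in\pi^{-1}(q)$. Any two such $\beta$ differ by a constant on $P_m$, which has positive measure. By Corollary \ref{corS} they are equal. This proves Theorem \ref{toric}. \fin

\begin{rem}
The family $X^\vee$ gives in the same way a homeomorphism $\partial Q\to\partial P$. Mirror symmetry predicts that it is the inverse of $\pi\circ T$. We do not prove this.
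\end{rem}

\section{Appendix}

The following lemma says that interpolating between two points of the skeleton gives a norm which is again computed on the skeleton. It is related to the two-parameter degenerations of \cite{BL}. We derive it from the positivity theorem of Berndtsson \cite[Theorem 1.2]{Be}, in this form. Let $M$ be a compact K\"ahler manifold and $F$ a line bundle on $M$. Let $e^{-\psi_\zeta}$, for $\zeta$ in a plane domain, be smooth metrics on $F$ whose curvature is semipositive jointly in all variables. Then the logarithm of the dual $L^2$ norm of any fixed linear functional on $H^0(M,K_M+F)$ is subharmonic in $\zeta$.

\begin{lem}
Let $z_0,z_1$ be rational points of $\Sigma$, let $0<s<1$ be rational, and define $\Phi$ and $N$ by (\ref{Phi}) and (\ref{N}). Then
$$
\max_{y\in\Sigma}|\sigma|_ye^{-l\Phi(y)}=N(\sigma)\qquad\forall\ \sigma\in R_l .
$$
\label{A.1}
\end{lem}

\noindent{\bf Proof.}\ The theta sections are orthogonal for both sides, so let $\sigma=\theta$ be one of them. The inequality $\le$ follows from the definition of $\Phi$.

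By (B), $N(\sigma')\le|\sigma'|_{z_0}^{1-s}|\sigma'|_{z_1}^s$ for every section $\sigma'$, with equality for theta sections. Hence $N(\theta_\alpha^m)\le N(\theta_\alpha)^m$. On $X^{an}$ define
$$
\Phi_j=\frac1j\max_{\theta_\alpha\in R_j}\log\frac{|\theta_\alpha|}{N(\theta_\alpha)} .
$$
Expanding powers of theta sections, we find $\Phi_i\le\Phi_j$ whenever $i$ divides $j$. Also $\sup_j\Phi_j=\Phi$ on $\Sigma$. For $j$ divisible by $l$ we thus have
\begin{equation}
|\theta|e^{-l\Phi_j}\le N(\theta)\qquad\mbox{on}\ X^{an}.
\label{up}
\end{equation}
It suffices to find, for each such $j$, a point $y_j\in\Sigma$ where equality holds. Indeed, a limit point $y$ of $\{y_{m!}\}$ then satisfies $|\theta|_ye^{-l\Phi_i(y)}\ge N(\theta)$ for all $i$.

Fix $j$. For $\theta_\alpha\in R_j$ and $\tau\in\R$ put
$$
a_\alpha(\tau)=(1-\tau)\log|\theta_\alpha|_{z_0}+\tau\log|\theta_\alpha|_{z_1}.
$$
On the complex manifold $X_t$, with ordinary absolute values, define
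$$
G_\tau=\Big(\sum_{\theta_\alpha\in R_j}|\theta_\alpha|^2|t|^{2a_\alpha(\tau)}\Big)^{l/j},\qquad
H_\tau(\eta)=\int_{X_t}\frac{|\eta|^2}{G_\tau}\,|\Omega_t|^2
$$
for $\eta\in H^0(X_t,lL)$. For small $t$ the theta sections of degree $l$ form a basis of this space. Let $\chi(\eta)$ be the coefficient of $\theta$, and let
$$
h(\tau)=\sup_{\eta\neq0}\frac{|\chi(\eta)|^2}{H_\tau(\eta)} .
$$
Since $a_\alpha$ is affine, $\log G_{{\rm Re}\,\zeta}$ is plurisubharmonic in all variables. By Berndtsson's theorem, $\log h$ is convex.

We estimate $h(0)$. The point $z_0$ is given by a component $E$, of some multiplicity $b$, of the central fiber of a normal crossing model. Near a general point of $E$ take coordinates $(w,x)$ with $t=w^b$. There $X_t$ consists of $b$ sheets. On each of them $G_0\le C$, and $|\Omega_t|^2$ is comparable to Lebesgue measure in $x$, because $\rho(z_0)=0$. Write the theta sections of degree $l$ as
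$$
w^{e_\alpha}f_\alpha(w,x),\qquad e_\alpha=-b\log|\theta_\alpha|_{z_0}.
$$
By (B) at $z_0$, the functions $f_\alpha(0,\cdot)$ with $e_\alpha$ in a fixed class modulo $b$ are linearly independent. Hence all the functions $(\omega,x)\mapsto\omega^{e_\alpha}f_\alpha(0,x)$, where $\omega^b=1$, are linearly independent, and their Gram matrix is positive definite. Summing over the sheets, we obtain for small $t$
$$
H_0(\eta)\ge c\,|\chi(\eta)|^2|t|^{-2\log|\theta|_{z_0}} .
$$
Thus $h(0)\le C|t|^{2\log|\theta|_{z_0}}$, and similarly $h(1)\le C|t|^{2\log|\theta|_{z_1}}$. By convexity $h(s)\le C|t|^{2\log N(\theta)}$. Since $\chi(\theta)=1$,
\begin{equation}
|t|^{2\log N(\theta)}H_s(\theta)\ge c>0 .
\label{low}
\end{equation}

Now choose an integer $k\geq1$ with all $ka_\alpha(s)\in\Z$. Take a normal crossing model on which the fractional ideal generated by the sections $t^{ka_\alpha(s)}\theta_\alpha^k$, $\theta_\alpha\in R_j$, is principal. In a chart with $t=\prod w_i^{b_i}$, let $v_i\in X^{an}$ be the point given by $\{w_i=0\}$. The integrand on the left of (\ref{low}) is at most $C\prod|w_i|^{2b_i\epsilon_i}$ times the logarithmic volume form of $X_t$, where
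$$
\epsilon_i=\rho(v_i)+\big(\log N(\theta)-\log|\theta|_{v_i}+l\Phi_j(v_i)\big).
$$
That volume form has mass $O(|\log|t||^n)$; compare \cite{BJ}. Both terms of $\epsilon_i$ are nonnegative, the second by (\ref{up}). If all $\epsilon_i\ge\epsilon>0$, the left side of (\ref{low}) would be $O(|t|^{2\epsilon}|\log|t||^n)$, a contradiction. So some $\epsilon_i$ vanishes. Then $v_i\in\Sigma$ and equality holds in (\ref{up}) at $v_i$, which is the required point $y_j$. \fin

\end{document}
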